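\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Mukai duality and the construction of Ricci-flat metrics on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\cf}{\emph{cf.} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
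\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\begin{abstract}
We show that iterated Mukai duality, starting from an arbitrary K\"ahler metric on a K3 surface, converges smoothly and exponentially fast to the Ricci-flat metric. This constructs every Ricci-flat K\"ahler metric on a K3 surface out of $SO(3)$ instantons, without solving a Monge-Amp\`ere equation.
\end{abstract}

\section{Introduction}

This paper studies Mukai duality as an operation on all K\"ahler metrics on a K3 surface, and shows that repeating the operation produces the Ricci-flat metric.

Mukai \cite{Mukai84}\cite{Mukai87} discovered that a compact moduli space $X^\vee$ of stable bundles over a K3 surface $X$, if it has complex dimension two, is another K3 surface. When $X$ carries a hyperk\"ahler metric, $X^\vee$ is a hyperk\"ahler quotient of a space of connections, so its $L^2$ metric is hyperk\"ahler too. This metric side of the duality was developed by Tyurin \cite{Tyurin}, Bartocci, Bruzzo and Hern\'andez Ruip\'erez \cite{BBH}, and Li \cite{Li}. Our starting point is Li's theorem that, under an irreducibility assumption, applying the construction twice returns the original hyperk\"ahler metric (\cite{Li}, Theorem 3.3). As a description of K3 metrics this is circular: each of the two metrics is a gauge theoretic quotient, but only once the other is known.

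We show that the circularity can be removed. Any K\"ahler metric $\omega$ on $X$ induces an $L^2$ K\"ahler metric $\omega^\vee$ on $X^\vee$. In turn $X$ is a moduli space of bundles over $X^\vee$, so we can define the \textbf{Mukai iteration}
\begin{equation}\label{iteration}
\omega_0=\omega,\qquad \omega_{n+1}=\omega_n^\vee .
\end{equation}
The even terms are K\"ahler metrics on $X$ in the class $[\omega]$, and the odd terms are K\"ahler metrics on $X^\vee$. The paper is organised in three Chapters.

Chapter \ref{Setup} sets up the iteration. The results there are known for projective K3 surfaces. We prove them for all K\"ahler classes, without using a hyperk\"ahler metric.

Chapter \ref{Maximum} contains the key inequality. Let $\sigma$ be the holomorphic 2-form, and write $\sigma\wedge\bar\sigma=\rho_\omega\,\omega^2/2$. Then $\log\rho_\omega$ is a Ricci potential, and $\omega$ is Ricci-flat exactly when $\rho_\omega$ is constant. On $X^\vee$ we use Mukai's symplectic form in place of $\sigma$.

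\begin{thm}(\cf Theorem \ref{maxprinciple} and Corollary \ref{fixedpoints})
If $\omega$ is not Ricci-flat, then at every point of $X^\vee$
\[
\min_X\rho_\omega<\rho_{\omega^\vee}<\max_X\rho_\omega .
\]
A K\"ahler metric satisfies $\omega^{\vee\vee}=\omega$ if and only if it is Ricci-flat.
\end{thm}

Chapter \ref{Convergence} shows that three steps of the iteration convert a bound on the volume form into bounds on all derivatives of the metric. This leads to our main result.

\begin{thm}\label{main}(\cf Proposition \ref{existence} and Theorem \ref{convergence})
Every K3 surface $X$ with a K\"ahler class $\kappa$ has a Mukai dual, which can be taken to be a moduli space of $SO(3)$ instantons with $p_1=-8$. For any Mukai dual, of any rank, and any K\"ahler metric $\omega_0\in\kappa$, the metrics $\omega_{2n}$ converge to a Ricci-flat K\"ahler metric $\omega_\infty\in\kappa$, and
\[
\|\omega_{2n}-\omega_\infty\|_{C^m}\le C_m\,\theta^n,\qquad n\ge 2,\quad m\ge0 .
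\]
The rate $\theta<1$ is independent of $\omega_0$ and $m$. The constants $C_m$ depend on $\omega_0$ only through upper and lower bounds for its volume form.
\end{thm}

\begin{rmk}
The existence of a Ricci-flat metric in $\kappa$ is Yau's theorem \cite{Yau}. We do not assume it, so Theorem \ref{main} gives a gauge theoretic proof of it for K3 surfaces. The only nonlinear equation solved is the anti-self-duality (ASD) equation. It has to be solved at every step, so we do not obtain a closed formula, and our value of $\theta$ comes from a compactness argument.
\end{rmk}

\begin{rmk}
The continuity method \cite{Yau}, the K\"ahler-Ricci flow \cite{Cao} and its discretisation \cite{Rubinstein} all solve Monge-Amp\`ere equations. Donaldson's iterations \cite{DonaldsonNumerical} need an integral K\"ahler class and converge to balanced metrics, after which one must take a second limit in the degree of the embedding. In contrast the rank in (\ref{iteration}) stays fixed. The constructions in \cite{Topiwala}\cite{DonaldsonKummer}\cite{FXY}, and the hyperk\"ahler quotient proposed by Kachru, Tripathy and Zimet \cite{KTZ}, start from Kummer surfaces or flat orbifolds.
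\end{rmk}

\section{Mukai duality for K\"ahler metrics}\label{Setup}

Section \ref{Dual} defines Mukai duals and shows that one always exists. Section \ref{Metric} expresses the $L^2$ metric through the curvature of the universal bundle, and Section \ref{Double} shows that the roles of $X$ and $X^\vee$ can be exchanged. As in \cite{Li} the structure group is $PU(r)$. Its holomorphic counterpart is described by twisted bundles, for which our conventions are in the Appendix.

\subsection{The Mukai dual}\label{Dual}

Let $X$ be a K3 surface, not necessarily projective, with a K\"ahler class $\kappa$. We normalise the holomorphic 2-form by $\int_X\sigma\wedge\bar\sigma=\kappa^2/2$. Fix $r\ge2$ and $w\in H^2(X,\Z/r)$, and consider $w$-twisted holomorphic bundles $E$ of rank $r$ with trivial determinant. Hermitian metrics $h$ on $E$ always have determinant one, and $c_2(E)$ is represented by
\[
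c_2(h)=\frac{1}{8\pi^2}\Tr(F_h\wedge F_h).
\]
Stability means slope stability with respect to $\kappa$.

Let $\omega\in\kappa$ be a K\"ahler metric. By the Hitchin-Kobayashi correspondence (\cite{Donaldson85}\cite{UY}, and \cite{Wang}\cite{Perego} for twisted bundles), a stable $E$ has a unique \textbf{Hermitian-Yang-Mills} (HYM) metric, defined by $F_h\wedge\omega=0$. This identifies stable bundles with irreducible ASD $PU(r)$ connections. For such $E$ the bundle $\End_0E$ of traceless endomorphisms has $H^0=H^2=0$, so Riemann-Roch gives
\begin{equation}\label{dimension}
\dim H^1(X,\End_0E)=2r\,c_2(E)-2(r^2-1).
\end{equation}

\begin{Def}
Let $X^\vee$ be the moduli space of stable bundles as above with $c_2(E)=r$. It is a smooth complex surface. If it is compact and nonempty, we call it a \textbf{Mukai dual} of $(X,\kappa)$.
\end{Def}

The condition $c_2=r$ says that the Mukai vector is isotropic. In particular, compact two-dimensional moduli spaces of ordinary stable bundles are included, by taking $w=c_1 \bmod r$.

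Since $X$ is simply connected, the projectivisation of a stable bundle has no automorphisms. Hence the local universal families glue to a \textbf{universal bundle} $\E\to X\times X^\vee$ with trivial determinant, twisted by $w+w^\vee$ for some $w^\vee\in H^2(X^\vee,\Z/r)$. We write $\E_y\to X$ and $\E_x\to X^\vee$ for its restrictions, where $y\in X^\vee$ and $x\in X$.

\begin{prop}\label{existence}
Every pair $(X,\kappa)$ has a Mukai dual with $r=2$.
\end{prop}

\begin{proof}
Let $N\subset H^2(X,\Z)$ consist of the classes orthogonal to $\kappa$ and $\sigma$. Its rank is at most $19$, so its image in $H^2(X,\Z/2)$ is a proper subspace. The K3 lattice is generated by isotropic vectors, namely the standard basis $e,f$ of a hyperbolic plane and the vectors $e+\lambda-\frac12\lambda^2f$ with $\lambda\perp e,f$. Thus we can choose $w$ outside the image of $N$, with an isotropic integral lift. Every lift $c$ of $w$ then has $c^2\equiv0 \bmod 4$.

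Fix a K\"ahler metric $\omega\in\kappa$. A reducible ASD $SO(3)$ connection splits as $\R\oplus L$, where $c_1(L)\in N$ is a lift of $w_2$. So all ASD connections with $w_2=w$ are irreducible. Their charge $c_2=-p_1/4$ is an integer, and (\ref{dimension}) forces $c_2\ge2$. Bubbling preserves $w_2$ and lowers the charge, so by Uhlenbeck's theorem (\cite{DK}, Section 4.4) the moduli space of charge $2$ is compact.

It remains to show that it is nonempty. Choose lifts $c_j$ of $w$ whose directions converge to that of $\kappa$. After dividing by odd integers they are primitive. By the local Torelli theorem and the stability of K\"ahler metrics under deformation, there are deformations $X_j\to X$ with Picard group $\Z c_j$, carrying K\"ahler metrics in the classes $\R_{>0}c_j$ which converge smoothly to $\omega$.

On a polarised K3 surface, every primitive isotropic Mukai vector of positive rank is realised by a slope semistable sheaf (\cite{Mukai87}, Section 5). We apply this to $(2,c_j,c_j^2/4)$. The sheaf is slope stable because $c_j$ generates the Picard group. If it has colength $\ell$ in its double dual, then the Mukai vector of the double dual has square $-4\ell$. Stability makes this at least $-2$, so $\ell=0$. We obtain ASD connections on $X_j$ with $w_2=w$ and charge $2$. An Uhlenbeck limit is an ASD connection on $(X,\omega)$ with $w_2=w$ and charge at most $2$, hence exactly $2$.
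\end{proof}

\subsection{The dual metric}\label{Metric}

From now on we fix a Mukai dual. Given a K\"ahler metric $\omega\in\kappa$, let $h$ be the metric on $\E$ which is HYM on each $\E_y$. The linearisation of the HYM equation is the Laplacian on $\End_0\E_y$, which is invertible. By the implicit function theorem, $h$ is smooth on $X\times X^\vee$ and depends continuously on $\omega$ in the $C^\infty$ topology.

We write $dv=\omega^2/2$. For $a,b\in\Omega^{0,1}(X,\End_0\E_y)$, define
\[
(a,b)=\int_X\langle a,b\rangle\,dv=\int_X\ii\Tr(b^*\wedge a)\wedge\omega,
\qquad
B(a,b)=\int_X\Tr(a\wedge b)\wedge\sigma ,
\]
where the adjoint is taken with respect to $h$. The skew form $B$ descends to $H^1(X,\End_0\E_y)$, where it is nondegenerate by Serre duality. Let $y^1,y^2$ be local holomorphic coordinates on $X^\vee$, and consider the mixed curvature components
\[
a_\alpha=(\iota_{\partial/\partial y^\alpha}F_h)|_{X\times\{y\}}\in\Omega^{0,1}(X,\End_0\E_y).
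\]
They represent the Kodaira-Spencer classes, so they give a basis of $H^1$. The operator $\db$ will always act along $X$.

\begin{lem}\label{fibreintegral}(Compare \cite{ST}, and \cite{Li} Proposition 3.1)
The forms $a_\alpha$ are harmonic, and
\begin{align*}
\omega^\vee&:=\int_Xc_2(h)\wedge\omega=\frac{1}{4\pi^2}\sum_{\alpha,\beta}(a_\alpha,a_\beta)\,\ii\,dy^\alpha\wedge d\bar y^\beta,\\
\sigma^\vee&:=\int_Xc_2(h)\wedge\sigma=-\frac{1}{4\pi^2}B(a_1,a_2)\,dy^1\wedge dy^2 .
\end{align*}
\end{lem}

\begin{proof}
Write $\omega=\ii g_{i\bar l}\,dz^i\wedge d\bar z^l$. We differentiate $g^{i\bar l}F_{i\bar l}=0$ along $y^\alpha$ and use the Bianchi identity $\nabla_\alpha F_{i\bar l}=\nabla_iF_{\alpha\bar l}$. The result is $\db^*a_\alpha=0$.

The part of $F_h$ along $X$ wedges to zero with both $\omega$ and $\sigma$. So only the square of the mixed part $\sum(dy^\alpha\wedge a_\alpha-d\bar y^\alpha\wedge a_\alpha^*)$ contributes to the two integrals, and expanding it gives the formulae.
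\end{proof}

Both forms are closed, being fibre integrals of closed forms. Thus $\omega^\vee$ is a K\"ahler metric, which we call the \textbf{dual metric}, and $\sigma^\vee$ is a holomorphic symplectic form which does not depend on $\omega$. Their classes are the images of $\kappa$ and $[\sigma]$ under Donaldson's map
\[
\mu:H^2(X)\to H^2(X^\vee),\qquad \mu(\gamma)=\int_Xc_2(\E)\cup\gamma .
\]
We put $\kappa^\vee=\mu(\kappa)$. Integration over $X^\vee$ similarly defines $\mu^\vee:H^2(X^\vee)\to H^2(X)$, which is the adjoint of $\mu$.

\subsection{The double dual}\label{Double}

\begin{thm}\label{doubledual}
The Mukai dual $X^\vee$ is a K3 surface, and $\mu,\mu^\vee$ are mutually inverse isometries. The bundles $\E_x$ are $\kappa^\vee$-stable, and $X$ is a Mukai dual of $(X^\vee,\kappa^\vee)$ with the same universal bundle $\E$.
\end{thm}

In the projective case this is due to Mukai \cite{Mukai87}, Bridgeland \cite{Bridgeland} and C\u{a}ld\u{a}raru \cite{Caldararu}, and for the stability see Yoshioka \cite{Yoshioka} and Huybrechts \cite{Huybrechts}. We adapt their arguments.

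\begin{proof}
Let $Y$ be a connected component of $X^\vee$. It is a compact K\"ahler surface with trivial canonical bundle. Let $p,q$ be the projections of $X\times Y$ to $X,Y$. Consider the functors
\[
\Phi(\F)=Rp_*(\E\otimes q^*\F),\qquad \Psi(\G)=Rq_*(\E^*\otimes p^*\G)[2]
\]
between the derived categories of $(-w^\vee)$-twisted sheaves on $Y$ and $w$-twisted sheaves on $X$. By duality $\Psi$ is both left and right adjoint to $\Phi$.

\emph{Step 1: $\Phi$ is an equivalence.} The kernel of $\Psi\Phi[-2]$ is a complex on $Y\times Y$ whose fibres compute $\Ext^*(\E_y,\E_{y'})$. These groups vanish for $y\ne y'$, by stability, Serre duality and Riemann-Roch. Near a point of the diagonal the complex has the minimal form $\OO\to\OO^2\to\OO$, and both maps vanish along the diagonal. Their derivatives in $y'$ are the products with the Kodaira-Spencer classes. Since these classes form a basis of $H^1$ and $B$ is nondegenerate, each map consists of two functions with independent differentials. So this is the Koszul complex of the diagonal, and the trace trivialises its top cohomology. Hence $\Psi\Phi$ is isomorphic to the identity, and $\Phi$ is fully faithful.

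For any $\G$, the cone $\G'$ of $\Phi\Psi\G\to\G$ satisfies $\Psi\G'=0$. Since $\Psi$ is also a left adjoint, $\G\simeq\Phi\Psi\G\oplus\G'$. A skyscraper sheaf $\OO_x$ is indecomposable and $\Psi\OO_x=\E_x^*[2]$ is nonzero, so
\begin{equation}\label{skyscraper}
\Phi(\E_x^*)=\OO_x[-2].
\end{equation}
Thus every $\G'$ is orthogonal to all skyscraper sheaves, and must vanish. This proves the equivalence.

A point $y\in X^\vee\setminus Y$ would have $\Psi\E_y=0$, so $Y=X^\vee$. Applying $\Psi$ to $\Ext^*(\OO_x,\OO_{x'})$, we see that the $\E_x$ are pairwise non-isomorphic, that $\chi(\E_x,\E_x)=0$, and that the Kodaira-Spencer maps of this family are isomorphisms.

\emph{Step 2: cohomology.} By Grothendieck-Riemann-Roch, $\Phi$ and $\Psi$ induce maps $\Phi^H,\Psi^H$ on rational cohomology which preserve parity, are compatible with Mukai vectors, and satisfy $\Psi^H\Phi^H=1$. So $b_1(Y)=0$, the surface $Y$ is K3, and the two maps are mutually inverse. The equation $\chi(\E_x,\E_x)=0$ now gives $c_2(\E_x)=r$. Both $\E_y$ and $\E_x^*$ therefore have Mukai vector $(r,0,0)$. Thus each of $\Phi^H,\Psi^H$ maps $H^4$ onto $H^0$, and hence also $H^0$ onto $H^4$. Their components from $H^2$ to $H^2$ are $-\mu^\vee$ and $-\mu$. It follows that $\mu\mu^\vee=1$, and that
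\begin{equation}\label{degree}
\deg\Phi(\F)=-\mu^\vee(c_1(\F))\cdot\kappa=-\deg\F ,
\end{equation}
where degrees on $Y$ refer to $\kappa^\vee$.

\emph{Step 3: stability.} Let $\F$ be a torsion free sheaf on $Y$, and let $\Phi^i\F$ be the cohomology sheaves of $\Phi\F$, for $i=0,1,2$. We make two claims.

First, the torsion free sheaf $\Phi^0\F$ is zero or has negative degree. Otherwise it contains a stable sheaf $\G$ of degree $\ge0$. Then $\Ext^2(\E_y,\G)=\Hom(\G,\E_y)^*$ is nonzero for at most one $y$, so the top cohomology sheaf $\mathcal H^0(\Psi\G)$ is torsion. This gives the contradiction $\Hom(\G,\Phi\F)=\Hom(\Psi\G,\F)=0$.

Second, $\Phi^2\F$ has finite support or positive degree. Otherwise it has a nonzero map to a stable locally free sheaf $\G$ of degree $\le0$. Then $\Hom(\E_y,\G)$ is nonzero for at most one $y$, so $q_*(\E^*\otimes p^*\G)=0$. This gives the contradiction $\Hom(\Phi\F,\G[-2])=\Hom(\F,\Psi\G[-2])=0$.

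Now let $0\to\F_1\to\E_x^*\to\F_2\to0$ be exact, with $\F_2$ torsion free and $0<\rk\F_1<r$. By (\ref{skyscraper}) we have $\Phi^0\F_1=0$ and $\Phi^1\F_1=\Phi^0\F_2$. By (\ref{degree}) and the claims,
\[
\deg\F_1=\deg\Phi^0\F_2-\deg\Phi^2\F_1\le0 .
\]
In the case of equality, $\Phi\F_1[2]$ is a sheaf of finite length. Applying $\Psi$ shows that $r$ divides $\rk\F_1$, which is impossible. So $\E_x^*$ and $\E_x$ are stable.

Finally, a stable bundle of the same type as the $\E_x$ but different from all of them would have its dual annihilated by $\Phi$. So $X$ is the whole moduli space.
\end{proof}

In particular $\kappa^{\vee\vee}=\kappa$, $\sigma^{\vee\vee}=\sigma$, and $\int\sigma^\vee\wedge\bar\sigma^\vee=(\kappa^\vee)^2/2$. The iteration (\ref{iteration}) is now well defined, and every statement below also holds with $X$ and $X^\vee$ exchanged.

\section{A maximum principle for Mukai duality}\label{Maximum}

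In this Chapter we compare the functions $\rho=\rho_\omega$ on $X$ and $\rho^\vee=\rho_{\omega^\vee}$ on $X^\vee$, defined by
\[
\sigma\wedge\bar\sigma=\rho\,\frac{\omega^2}{2},\qquad \sigma^\vee\wedge\bar\sigma^\vee=\rho^\vee\,\frac{(\omega^\vee)^2}{2}.
\]
By our normalisation both have mean value $1$. Section \ref{Averages} traps each value of $\rho^\vee$ between two \textbf{weighted averages} of $\rho$, and Section \ref{Fixed} draws the first consequences.

\subsection{The volume form of the dual metric}\label{Averages}

Fix $y\in X^\vee$. We consider forms $a,b\in\Omega^{0,1}(X,\End_0\E_y)$ satisfying
\begin{align}
\db a&=0, & \db^*a&=0, & \|a\|_{L^2}&=1,\label{formA}\\
\db b&=0, & \db^*(\rho b)&=0, & \|b\|_{L^2}&=1.\label{formB}
\end{align}
The form $b$ is harmonic for the Hermitian metric on $\End_0\E_y$ multiplied by $\rho$. Since $H^1\ne0$, both systems have solutions by Hodge theory.

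\begin{prop}\label{averages}
For any solutions of (\ref{formA}) and (\ref{formB}),
\[
\int_X\rho\,|b|^2\,dv\ \le\ \rho^\vee(y)\ \le\ \int_X\rho\,|a|^2\,dv .
\]
\end{prop}

\begin{proof}
At a point of $X$ choose coordinates with $\omega=\ii\sum dz^j\wedge d\bar z^j$. Then $\sigma=\lambda\,dz^1\wedge dz^2$ with $|\lambda|^2=\rho$. For $u=\sum u_j\,d\bar z^j$ and $u'=\sum u'_j\,d\bar z^j$ we have
\begin{equation}\label{pointwise}
\Tr(u\wedge u')\wedge\sigma=\lambda\Tr(u_1u_2'-u_2u_1')\,dv .
\end{equation}
The coefficient of $dv$ has modulus at most $\sqrt\rho\,|u||u'|$.

Complete $a$ to an orthonormal basis $a,a'$ of the harmonic forms. By Lemma \ref{fibreintegral} we have $\rho^\vee(y)=|B(a,a')|^2$. The upper bound follows from (\ref{pointwise}) and the Cauchy-Schwarz inequality.

For the lower bound, recall that $B$ is a skew form on the two-dimensional space $H^1$, and that harmonic projection does not increase norms. Hence
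\begin{equation}\label{operatornorm}
|B(u,u')|^2\le\rho^\vee(y)\,\|u\|_{L^2}^2\|u'\|_{L^2}^2\qquad\text{whenever }\db u=\db u'=0.
\end{equation}
Define $Jb=\bar\lambda\,(b_1^*\,d\bar z^2-b_2^*\,d\bar z^1)$. By (\ref{pointwise}) this is characterised invariantly by
\[
\Tr(u\wedge Jb)\wedge\sigma=\rho\,\langle u,b\rangle\,dv\qquad\text{for all }u,
\]
and it satisfies $|Jb|^2=\rho|b|^2$. For every section $\xi$ of $\End_0\E_y$ we have $B(\db\xi,Jb)=(\db\xi,\rho b)=0$. Integrating by parts, we see that $\db(Jb)=0$. Let $I=\int_X\rho|b|^2dv$. Then $B(b,Jb)=I=\|Jb\|^2_{L^2}$, so (\ref{operatornorm}) gives $I^2\le\rho^\vee(y)\,I$.
\end{proof}

\begin{rmk}
When $\rho=1$, the operator $J$ is the quaternionic structure on harmonic forms which underlies the hyperk\"ahler quotient. In general $J$ does not preserve harmonic forms. What survives is that it takes a closed form in the weighted gauge (\ref{formB}) to a closed form.
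\end{rmk}

\subsection{Fixed points of double duality}\label{Fixed}

The forms $a$ and $b$ lie in the kernels of Dolbeault Laplacians, which have scalar principal symbol. By unique continuation \cite{Aronszajn}, each of them is nonzero on a dense open subset of $X$. So $|a|^2dv$ and $|b|^2dv$ are probability measures of full support, and Proposition \ref{averages} gives

\begin{thm}\label{maxprinciple}(Maximum principle)
For every K\"ahler metric $\omega\in\kappa$ and every $y\in X^\vee$,
\[
\min_X\rho\le\rho^\vee(y)\le\max_X\rho .
\]
Both inequalities are strict unless $\rho\equiv1$.
\end{thm}

\begin{cor}\label{fixedpoints}
We have $\omega^{\vee\vee}=\omega$ if and only if $\omega$ is Ricci-flat.
\end{cor}

\begin{proof}
If $\omega$ is not Ricci-flat, then $\max\rho^{\vee\vee}\le\max\rho^\vee<\max\rho$, so $\omega^{\vee\vee}\ne\omega$. If $\rho=1$ then $\rho^{\vee\vee}=1$, and we use Calabi's uniqueness argument. Writing $\omega^{\vee\vee}-\omega=\ii\partial\db u$, we have $(\omega^{\vee\vee}+\omega)\wedge\ii\partial\db u=0$, so $u$ is constant.
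\end{proof}

\section{Convergence of the iteration}\label{Convergence}

For $L\ge1$, let $\K_L(X)$ be the set of K\"ahler metrics $\omega\in\kappa$ with $L^{-1}\le\rho_\omega\le L$. By the maximum principle, duality maps $\K_L(X)$ into $\K_L(X^\vee)$. A bound on the volume form gives no pointwise control of a metric, so this alone does not make the iteration precompact. The missing ingredient is that duality is \textbf{smoothing}.

\begin{thm}\label{smoothing}
The metrics $\omega^{\vee\vee\vee}$, for $\omega\in\K_L(X)$, are uniformly positive and uniformly bounded in $C^m$ for every $m$.
\end{thm}

Each of the three steps improves the regularity. Section \ref{Czero} bounds the HYM metrics, and deduces that the first dual is uniformly equivalent to a fixed metric. Section \ref{Higher} gives a $C^1$ bound on the second dual and $C^m$ bounds on the third. Section \ref{Contraction} combines the resulting compactness with Proposition \ref{averages} to prove convergence.

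We fix an arbitrary background K\"ahler metric $\chi\in\kappa$, and let $k$ be the metric on $\E$ which is $\chi$-HYM on each $\E_y$. Constants may depend on these choices and on $L$, but not otherwise on $\omega$, and never on $y$. We write $\Delta_\omega=g^{i\bar l}\partial_i\partial_{\bar l}$.

The bundles $\End_0\E_y$ have no nonzero parallel sections, and $X^\vee$ is compact. So Rellich's theorem gives Poincar\'e inequalities for the background metrics,
\begin{equation}\label{poincare}
\|\xi\|_{L^1}\le C\|\nabla^k\xi\|_{L^1},\qquad \|\xi\|_{L^2}\le C\|\db\xi\|_{L^2},\qquad \xi\in\Gamma(X,\End_0\E_y).
\end{equation}
For the second one we used the identity $\nabla^*\nabla=2\db^*\db$, which holds for any HYM metric.

\subsection{Uniform bounds on the HYM metrics}\label{Czero}

In this Section we assume only that $\omega\in\K_L(X)$. Uniform estimates for HYM metrics over degenerating K\"ahler metrics are known in other settings, see for instance \cite{FuOu}. We give a direct argument which needs no auxiliary Monge-Amp\`ere equation. The first Lemma is the Alexandrov-Bakelman-Pucci method, in the form used by B\l{}ocki \cite{Blocki} and Sz\'ekelyhidi \cite{Szekelyhidi}.

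\begin{lem}\label{ABP}
If a smooth function $f$ satisfies $\Delta_\omega f\ge\tr_\omega\chi-A$ for a constant $A>0$, then
\[
\sup_Xf\le C\Big(1+\int_X\max(f,0)\,\chi^2\Big),
\]
where $C$ also depends on $A$.
\end{lem}

\begin{proof}
Take a unit coordinate ball centred at a maximum point of $f$, on which $\chi$ is uniformly equivalent to the Euclidean metric. Fix a uniform $\epsilon>0$ with $\epsilon\ii\partial\db|z|^2\le\chi$, and set $u=f(0)-f+\epsilon|z|^2$. Then $u(0)=0$, we have $u\ge\epsilon$ on the boundary, and $\Delta_\omega u\le A$.

Let $S$ be the set of interior points where $u\le\epsilon$ and the real Hessian satisfies $D^2u\ge0$. For each $p\in\R^4$ with $|p|<\epsilon$, the function $u-p\cdot z$ has a nonpositive minimum at an interior point. This point lies in $S$, and $Du=p$ there. By the area formula, $\int_S\det D^2u\ge C^{-1}\epsilon^4$. On the other hand, on $S$ we have
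\[
\det D^2u\le16\det(u_{i\bar l})^2,\qquad \det(u_{i\bar l})\le\det(g_{i\bar l})\Big(\frac{\Delta_\omega u}{2}\Big)^2\le C ,
\]
where the last step uses $\rho\ge L^{-1}$. So the measure of $S$ is bounded below. Since $f\ge\sup f-\epsilon$ on $S$, the claim follows.
\end{proof}

Write $\omega=\chi+\ii\partial\db\varphi$ with $\sup\varphi=0$. Since $\Delta_\chi\varphi\ge-2$, Green's formula for $\chi$ bounds $\int|\varphi|\chi^2$. Since $\Delta_\omega(-\varphi)=\tr_\omega\chi-2$, the Lemma gives
\begin{equation}\label{potential}
\sup_X|\varphi|\le C.
\end{equation}

\begin{prop}\label{HYMbound}
We have $C^{-1}k\le h\le Ck$.
\end{prop}

\begin{proof}
We work on a fixed $\E_y$, and write $h=ke^s$ with $s$ traceless and Hermitian. The idea is to compare Donaldson's functionals \cite{Donaldson85} for the two K\"ahler metrics $\omega$ and $\chi$. Let $F_t$ be the curvature of $h_t=ke^{ts}$, so that $\frac{d}{dt}F_t=\db\partial_{h_t}s$, and put
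\[
R=\int_0^1\ii\Tr(sF_t)\,dt .
\]
This real $(1,1)$-form satisfies $\ii\partial\db R=4\pi^2(c_2(h)-c_2(k))$. For any K\"ahler form $\eta$, let $m_\eta(t)=\int_X\ii\Tr(sF_t)\wedge\eta$. Integration by parts gives
\[
m_\eta'(t)=\|\db s\|^2_{L^2(h_t,\eta)}\ge0 .
\]

Since $h$ is $\omega$-HYM we have $m_\omega(1)=0$, so $\int_XR\wedge\omega\le0$. The 4-forms $c_2(h)$ and $c_2(k)$ have integral $r$. They are pointwise nonnegative, because each connection is ASD for its own K\"ahler metric. Hence by (\ref{potential}),
\begin{equation}\label{upper}
\int_XR\wedge\chi=\int_XR\wedge\omega-4\pi^2\int_X\varphi\,\big(c_2(h)-c_2(k)\big)\le4\pi^2r\sup|\varphi|\le C.
\end{equation}

The left side involves only the background metrics, and we bound it from below as in \cite{Donaldson87}. Norms without subscripts refer to $k$ and $\chi$. We have $m_\chi(0)=0$ and $|\db s|^2_{h_t,\chi}\ge e^{-2t|s|}|\db s|^2$, so
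\[
\int_XR\wedge\chi=\int_0^1(1-t)\,m_\chi'(t)\,dt\ge C^{-1}\int_X\frac{|\db s|^2}{1+|s|}\,\chi^2 .
\]
As $s$ is Hermitian, $|\nabla^ks|^2=2|\db s|^2$. By (\ref{poincare}), (\ref{upper}) and Cauchy-Schwarz,
\[
\|s\|_{L^1}^2\le C\|\db s\|_{L^1}^2\le C\,(1+\|s\|_{L^1}).
\]
Thus $\|s\|_{L^1}\le C$.

Finally, $\Tr e^s$ is the squared norm of the identity map $(\E_y,k)\to(\E_y,h)$, which is a holomorphic section of the Hom bundle. Since $h$ is $\omega$-HYM, the Bochner formula gives
\[
\Delta_\omega\log\Tr e^s\ge-|g^{i\bar l}(F_k)_{i\bar l}|\ge-A\tr_\omega\chi ,
\]
where $A$ depends only on the background. So $f=\log\Tr e^s-(A+1)\varphi$ satisfies $\Delta_\omega f\ge\tr_\omega\chi-2(A+1)$, and it is bounded in $L^1$. By Lemma \ref{ABP} the eigenvalues of $s$ are bounded above. Their sum is zero, so they are also bounded below.
\end{proof}

Let $a^k_\alpha$ be the mixed curvature components of $k$. We take them in a fixed finite set of coordinate charts on $X^\vee$.

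\begin{cor}\label{firstdual}
If $\omega\in\K_L(X)$, then $C^{-1}\chi^\vee\le\omega^\vee\le C\chi^\vee$.
\end{cor}

\begin{proof}
The harmonic form $a_\alpha$ minimises the $L^2$ norm in its class, and this class contains $a_\alpha^k$. By Proposition \ref{HYMbound},
\[
(a_\alpha,a_\alpha)\le\int_X\ii\Tr\big((a_\alpha^k)^*\wedge a_\alpha^k\big)\wedge\omega\le C\int_X\chi\wedge\omega=C\kappa^2 .
\]
This is the upper bound. The lower bound follows, because $\rho^\vee\le L$ bounds the determinant of $\omega^\vee$ from below.
\end{proof}

\subsection{Regularity of the dual metrics}\label{Higher}

Let $\nabla_\alpha$ and $\nabla^k_\alpha$ be the covariant derivatives along $\partial/\partial y^\alpha$ for the Chern connections of $h$ and $k$. Their difference $\xi_\alpha=e^{-s}\nabla^k_\alpha e^s$ is a traceless endomorphism, and
\begin{equation}\label{gauge}
a_\alpha=a_\alpha^k-\db\xi_\alpha .
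\end{equation}
In this Section the constants may also depend on the number $M$ in the hypotheses.

\begin{prop}\label{seconddual}
If $\omega\in\K_L(X)$ and $M^{-1}\chi\le\omega\le M\chi$, then $\|\omega^\vee\|_{C^1}\le C$.
\end{prop}

\begin{proof}
We use the norms defined by $\omega$ and $h$, which are now uniformly equivalent to the background norms. We first bound $\xi=\xi_\alpha$ pointwise, by the truncation method of De Giorgi and Stampacchia. By (\ref{gauge}) and (\ref{poincare}) we have $\|\xi\|_{L^2}\le C$. Since $\db^*a_\alpha=0$ and $\nabla^*\nabla=2\db^*\db$,
\[
(\nabla\xi,\nabla\psi)=2\,(a_\alpha^k,\db\psi)
\]
for every Lipschitz section $\psi$ of $\End_0\E_y$.

For $t>0$ let $U_t=\{|\xi|>t\}$. On this set write $\xi=|\xi|e$ and $\psi=(|\xi|-t)e$, and extend $\psi$ by zero. On $U_t$ we have
\[
\operatorname{Re}\langle\nabla\xi,\nabla\psi\rangle=\big|d|\xi|\big|^2+|\xi|(|\xi|-t)|\nabla e|^2\ge|\nabla\psi|^2\ge\big|d|\psi|\big|^2 .
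\]
As $a_\alpha^k$ is bounded, this gives $\|\nabla\psi\|^2_{L^2}\le C|U_t|$. By the $L^2$ bound there is a uniform $t_0$ with $|U_{t_0}|\le\frac12|X|$. For $t'>t\ge t_0$, the Sobolev-Poincar\'e inequality for the function $|\psi|$ yields
\[
(t'-t)^4\,|U_{t'}|\le\|\psi\|_{L^4}^4\le C|U_t|^2 .
\]
Take $t_j=t_0+T(1-2^{-j})$ with $T^4=256\,C|X|$. By induction $|U_{t_j}|\le16^{-j}|X|$, so $|\xi|\le t_0+T$.

We now differentiate the metric coefficients:
\[
\frac{\partial}{\partial y^\gamma}(a_\alpha,a_\beta)=(\nabla_\gamma a_\alpha,a_\beta)+(a_\alpha,\nabla_{\bar\gamma}a_\beta).
\]
By the Bianchi identity $\nabla_{\bar\gamma}a_\beta=\db F_{\beta\bar\gamma}$, so the last term vanishes. By (\ref{gauge}),
\[
\nabla_\gamma a_\alpha=\nabla_\gamma^ka_\alpha^k+[\xi_\gamma,a_\alpha^k]-[a_\gamma,\xi_\alpha]-\db\nabla_\gamma\xi_\alpha .
\]
The first three terms are bounded in $L^2$, and the fourth is orthogonal to $a_\beta$. This bounds the holomorphic derivatives, and the antiholomorphic ones follow by conjugation.
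\end{proof}

\begin{prop}\label{thirddual}
If in addition $\|\omega\|_{C^1}\le M$, then $\|\omega^\vee\|_{C^m}\le C_m$ for every $m$.
\end{prop}

\begin{proof}
We first bound the gradient of $h$ along $X$. We work in a coordinate ball with a holomorphic frame, chosen from a fixed finite atlas for $\E$. Then $h$ is a positive matrix, bounded together with its inverse. Put $\Gamma_j=h^{-1}\partial_jh$, so that $F_{j\bar l}=-\partial_{\bar l}\Gamma_j$, and regard each $\Gamma_j$ as a local section of $\End\E_y$. The Bianchi identity and the HYM equation give
\[
g^{i\bar l}\nabla_{\bar l}\nabla_i\Gamma_j=g^{i\bar l}\nabla_i\nabla_{\bar l}\Gamma_j=-g^{i\bar l}\nabla_jF_{i\bar l}=(\partial_jg^{i\bar l})F_{i\bar l}.
\]
Let $S=\sum|\Gamma_j|^2$ and $Q=\sum|\nabla\Gamma_j|^2$. Since $|F|^2\le CQ$, we obtain
\[
\Delta_\omega S\ge Q-C\sqrt{QS},\qquad |dS|\le C\sqrt{QS}.
\]
For a cutoff function $\zeta$ it follows that $\Delta_\omega(\zeta^2S)\ge-CS$. The HYM equation also gives
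\[
\Delta_\omega\Tr h=g^{i\bar l}\Tr(\Gamma_l^\dagger h\Gamma_i)\ge C^{-1}S .
\]
Thus $\zeta^2S+A\Tr h$ is subharmonic for a large uniform constant $A$, and the maximum principle bounds $\zeta^2S$.

The equation $\Delta_\omega h=g^{i\bar l}\,\partial_{\bar l}h\,h^{-1}\partial_ih$ now has Lipschitz coefficients and a bounded right side. The $W^{2,p}$ estimate, followed by the Schauder estimate, bounds $s$ in $C^{2,1/2}(X)$.

Next we differentiate in $y$. Over a coordinate ball $V\subset X^\vee$, identify the $(\E_y,k)$ with a fixed smooth Hermitian bundle. The HYM equation reads
\[
\mathcal P(y,s):=e^{s/2}\,g^{i\bar l}F_{i\bar l}(\db_y,ke^s)\,e^{-s/2}=0 .
\]
Here $\mathcal P:V\times C^{2,1/2}\to C^{0,1/2}$ is a smooth map on traceless Hermitian endomorphisms. Its derivatives of each order are bounded on bounded sets, uniformly in $\omega$, because $\omega$ does not depend on $y$. At our solution, $D_s\mathcal P$ is the operator $\frac12\nabla^*\nabla$ of $h$, composed on both sides with pointwise isomorphisms which are smooth functions of $s$. By (\ref{poincare}) and the Schauder estimate it has a uniformly bounded inverse. Differentiating $\mathcal P(y,s(y))=0$ repeatedly, we bound all $y$-derivatives of $s$ in $C^{2,1/2}(X)$. By (\ref{gauge}) this bounds all derivatives of $(a_\alpha,a_\beta)$.
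\end{proof}

Theorem \ref{smoothing} follows by applying Corollary \ref{firstdual} to $\omega$, Proposition \ref{seconddual} to $\omega^\vee$, and Proposition \ref{thirddual} to $\omega^{\vee\vee}$. All three metrics lie in $\K_L$ by Theorem \ref{maxprinciple}.

\subsection{Exponential convergence}\label{Contraction}

On compact sets of metrics, the maximum principle improves to a \textbf{contraction} of the oscillation $\osc\rho=\max\rho-\min\rho$.

\begin{lem}\label{contraction}
Let $\mathcal C$ be a set of K\"ahler metrics in $\kappa$ which is compact in the $C^\infty$ topology. There is $\delta\in(0,1)$ such that
\[
\osc\rho_{\omega^\vee}\le(1-\delta)\osc\rho_\omega\qquad\text{for all }\omega\in\mathcal C .
\]
\end{lem}

\begin{proof}
Consider the tuples $(\omega,y,y',a,b)$, where $\omega\in\mathcal C$, the form $a$ solves (\ref{formA}) on $\E_y$, and $b$ solves (\ref{formB}) on $\E_{y'}$. The HYM metrics depend continuously on $\omega$, so by elliptic estimates these tuples form a compact space. The continuous function
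\[
\int_X\min(|a|^2,|b|^2)\,dv
\]
is positive on it, because $a$ and $b$ are both nonzero on dense open sets. Let $\delta\in(0,1)$ be a lower bound. The positive and negative parts of $(|a|^2-|b|^2)dv$ have equal mass, which is at most $1-\delta$. By Proposition \ref{averages},
\[
\rho^\vee(y)-\rho^\vee(y')\le\int_X\rho\,(|a|^2-|b|^2)\,dv\le(1-\delta)\osc\rho .
\]
Since $y$ and $y'$ are arbitrary, this proves the Lemma.
\end{proof}

We can now prove the main result.

\begin{thm}\label{convergence}(Convergence)
There is $\theta<1$, depending only on $(X,\kappa)$ and the Mukai dual, with the following property. For every $\omega_0\in\K_L(X)$, the even terms of the Mukai iteration converge to a Ricci-flat K\"ahler metric $\omega_\infty\in\kappa$, and
\[
\|\omega_{2n}-\omega_\infty\|_{C^m}\le C(m,L)\,\theta^n,\qquad n\ge2 .
\]
The limit does not depend on $\omega_0$, and the odd terms converge smoothly to $\omega_\infty^\vee$.
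\end{thm}

\begin{proof}
Write $\rho_n=\rho_{\omega_n}$. All the $\omega_n$ lie in $\K_L$. By Theorem \ref{smoothing}, for $n\ge3$ they lie in $C^\infty$ compact sets of K\"ahler metrics on $X$ and $X^\vee$, which depend only on $L$. Lemma \ref{contraction} gives $\delta_L\in(0,1)$ with
\[
\osc\rho_{n+1}\le(1-\delta_L)\osc\rho_n,\qquad n\ge3 .
\]
Since $\rho_n$ has mean value $1$, we have $|\rho_n-1|\le\osc\rho_n$. So the iteration enters $\K_2$ after a number of steps bounded in terms of $L$. Taking $\theta=1-\delta_2$, we get $\|\rho_n-1\|_{C^0}\le C(L)\theta^n$. We interpolate this with the uniform $C^{2m}$ bound, to obtain
\[
\|\rho_{2n}-1\|_{C^m}\le C(m,L)\,\theta^n,\qquad n\ge2 .
\]

Write $\omega_{2n+2}-\omega_{2n}=\ii\partial\db u_n$. Then
\[
(\omega_{2n+2}+\omega_{2n})\wedge\ii\partial\db u_n=2\,(\rho_{2n+2}^{-1}-\rho_{2n}^{-1})\,\sigma\wedge\bar\sigma .
\]
This is a Poisson equation for the K\"ahler metric $\omega_{2n+2}+\omega_{2n}$, which ranges over a $C^\infty$ compact set. Linear elliptic estimates give $\|\omega_{2n+2}-\omega_{2n}\|_{C^m}\le C(m,L)\theta^n$. Summing the geometric series, $\omega_{2n}$ converges at the stated rate to a K\"ahler metric $\omega_\infty\in\kappa$. It has $\rho_{\omega_\infty}=1$, so it is Ricci-flat.

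The limit is unique by the argument in the proof of Corollary \ref{fixedpoints}. The statement about the odd terms follows from the continuity of $\omega\mapsto\omega^\vee$.
\end{proof}

Every K\"ahler metric in $\kappa$ lies in some $\K_L(X)$. Together with Proposition \ref{existence}, this proves Theorem \ref{main}.

\section*{Appendix: twisted bundles}

We collect our conventions, and refer to \cite{Caldararu}\cite{Perego} for the general theory.

Let $Z$ be a compact complex manifold, and represent $w\in H^2(Z,\Z/r)$ by a \v{C}ech cocycle $w_{ijl}$ of $r$-th roots of unity. A $w$-twisted sheaf consists of sheaves on the open sets of the cover, with gluing maps satisfying $g_{ij}g_{jl}g_{li}=w_{ijl}$. Lifting the transition functions of a holomorphic $PGL(r)$ bundle to $SL(r)$ gives a twisted bundle $E$ of rank $r$ with trivial determinant. On a simply connected manifold, $E$ is determined up to isomorphism by its projectivisation. Twists add under tensor products, so $\End E$ is an ordinary bundle.

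The cocycle is locally constant and unitary. Hence Hermitian metrics, Chern connections and Chern-Weil forms of $E$ are defined by the usual local formulae. In particular $c_1(E)=0$, and $c_2(E)$ is $-\frac1{2r}p_1$ of the adjoint bundle. Two metrics on $E$ differ by a section of $\End E$, so the twist plays no role in the analysis of Chapters \ref{Maximum} and \ref{Convergence}.

For a $w$-twisted coherent sheaf $\G$, the sheaf $\G\otimes E^*$ is untwisted. We put
\[
ch(\G)=ch(\G\otimes E^*)/ch(E^*)\in H^*(Z,\Q),
\]
which agrees with the Chern-Weil definition for bundles. The Mukai vector is $ch(\G)\sqrt{Td(Z)}$. On a surface with K\"ahler class $\kappa$ we set $\deg\G=c_1(\G)\cdot\kappa$. Slope stability and the Harder-Narasimhan and Jordan-H\"older filtrations are then defined as usual.

Derived categories consist of bounded complexes with coherent cohomology. The functor $\G\mapsto\G\otimes E^*$ identifies twisted sheaves with modules over $\End E$. Through this identification and the projection formula, relative duality \cite{RRV} and Grothendieck-Riemann-Roch \cite{OTT} for compact complex manifolds apply to the twisted direct images in Section \ref{Double}.

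\end{document}
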